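# Finiteness of arithmetic complex hyperbolic reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for each $n\ge2$ the group $PU(n,1)$ contains only finitely many conjugacy classes of maximal arithmetic lattices generated by complex reflections. This follows from a theorem on every rank one symmetric space of dimension at least three: in all congruence lattices outside a finite set of conjugacy classes, the elements of bounded translation length generate a subgroup of infinite index. In particular, only finitely many Picard modular groups of a given dimension are virtually generated by reflections, and all but finitely many of the corresponding varieties have infinite fundamental group.

## §0. Introduction

Up to conjugacy, there are only finitely many maximal arithmetic reflection groups in real hyperbolic spaces. This combines the work of Nikulin [N1], [N2], Vinberg [V], Long–Maclachlan–Reid [LMR], Agol [A] and Agol–Belolipetsky–Storm–Whyte [ABSW]. Another proof in each fixed dimension was found by Fisher and Hurtado [FH]. All these proofs use the fact that mirrors are walls, so that the quotient is a convex polyhedron. See [Be] for a survey and for open problems.

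The mirror of a complex reflection has real codimension two, and there is no such polyhedron. Lattices in $PU(n,1)$ generated by complex reflections were constructed by Mostow [M2], Deligne–Mostow [DM] and Allcock [Al], among others. As far as we know, the finiteness problem for the arithmetic ones has remained open in every dimension $n\ge2$. We solve it in Theorem 4.1.

The proof uses very little about reflections. Let $X$ be a symmetric space of non-compact type and rank one with $\dim_{\mathbb R}X\ge3$. For a lattice $\Gamma\subset\operatorname{Isom}(X)$ and $\ell\ge0$ put
$$
\Gamma[\ell]=\bigl\langle\,\gamma\in\Gamma \;\big|\; \inf_{x\in X}d(x,\gamma x)\le \ell\,\bigr\rangle. \tag{0.1}
$$
Thus $\Gamma[0]$ is generated by the elements of finite order and the parabolic elements. Theorem 3.1 says that, for fixed $X$ and $\ell$,
$$
[\Gamma:\Gamma[\ell]]=\infty \tag{0.2}
$$
*for all congruence lattices $\Gamma$ outside a finite set of conjugacy classes.*

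The Picard modular group $\Gamma_K=PU(2,1;\mathcal O_K)$ of an imaginary quadratic field $K$ shows the difficulty. If its mirrors were far apart, small cancellation theory would show that its reflections generate a subgroup of infinite index. But every $\Gamma_K$ contains the same non-elementary reflection group $O^+(2,1;\mathbb Z)$, so the mirrors never separate.

We therefore enlarge the thin part of $X$. Whenever two of its pieces come close and generate a non-elementary group, we add the totally geodesic subspace attached to this group. We then repeat the operation. Strong approximation shows that each added subspace is itself thin, with a worse constant which is still independent of $\Gamma$ (§1). The dimension grows at each step, so the process stops. The resulting set is locally quasiconvex, and the theory of rotating families applies to the stabilizers of its components (§2–§3).

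The main tools are Breuillard's height gap theorem [Br], used as in the arithmetic Margulis lemma of Frączyk–Hurtado–Raimbault [FHR], the strong approximation theorem of Nori and Weisfeiler, and Gromov's rotating families in the form given by Dahmani–Guirardel–Osin [DGO]. The idea of merging nearby subgroups until a free product appears is used in [KW] and [BiS], where the number of generators is bounded. Here there is no such bound.

Mark, Paupert and Polletta [MPP] showed that $\Gamma_K$ is virtually generated by complex reflections for $K=\mathbb Q(\sqrt{-d})$, $d=1,2,3,7,11$. In §4 we find that for all but finitely many $K$:

(a) no lattice commensurable with $\Gamma_K$ is generated by complex reflections;

(b) no such lattice is generated by elements of finite order (holomorphic or not) and parabolic elements;

(c) every smooth projective model of the Picard modular surface has infinite fundamental group.

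Our argument is for a fixed dimension, and it does not give an explicit list of exceptions.

## §1. Subgroups with short generators

### 1.1. Totally geodesic subspaces

We normalize the curvature of $X$ to be at most $-1$. Each side of a geodesic triangle, possibly with ideal vertices, then lies in the $1$-neighbourhood of the other two sides. Let $G=\operatorname{Isom}(X)$ and let $\mathfrak g$ be its Lie algebra. We identify $G$ with the real algebraic group $\operatorname{Aut}(\mathfrak g)\subset GL(\mathfrak g)$.

We write $|\gamma|_x=d(x,\gamma x)$. This is a convex function of $x$. If $C$ is a closed convex $\gamma$-invariant set and $x$ is the point of $C$ nearest to $y$, then
$$
|\gamma|_x\le|\gamma|_y. \tag{1.1}
$$
Since the curvature is negative, the inequality is strict when $y\notin C$ and $\gamma x\ne x$.

A discrete subgroup of $G$ has one of the following types (see [Bw1]).

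- It is *finite*, and fixes a point of $X$.
- It is *parabolic*: it is infinite, fixes a point of $\partial X$, and preserves the horospheres centred there.
- It is *axial*: it contains a loxodromic element and preserves its axis.
- It is *non-elementary*: it has no finite orbit in $X\cup\partial X$. It then contains a free group of rank two.

By a *subspace* of $X$ we mean a connected complete totally geodesic submanifold.

**Lemma 1.1.** *Let $\Lambda\subset G$ be discrete and non-elementary, and let $H$ be its Zariski closure in $G$. Then $H$ is reductive, and exactly one orbit $S(\Lambda)$ of $H$ is a subspace. We have $\dim S(\Lambda)\ge2$, and the derived group of the identity component of $H$ is transitive on $S(\Lambda)$. This subspace contains the axes of all loxodromic elements of $\Lambda$, and it contains $S(\Lambda')$ for every non-elementary $\Lambda'\subset\Lambda$.*

*Proof.* A non-trivial unipotent radical would have a unique fixed point in $\partial X$, and $\Lambda$ would fix this point. Hence $H$ is reductive. By Mostow's theorem [M1], it is stable under the Cartan involution of some $x\in X$. Write $\mathfrak h=\mathfrak k_H\oplus\mathfrak p_H$ for the corresponding decomposition. Then $Hx=\exp(\mathfrak p_H)x$ is a subspace. Its dimension is at least two because $\Lambda$ is non-elementary.

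As $X$ has rank one, no non-zero element of $\mathfrak p_H$ is central in $\mathfrak h$. Thus $\mathfrak p_H\subset[\mathfrak h,\mathfrak h]$, which gives the transitivity. The ideal boundary of any $H$-orbit is the limit set of $H$, and a subspace of positive dimension is the union of the lines with both ends in its boundary. This proves uniqueness and both inclusions. $\square$

### 1.2. Congruence lattices

**Definition 1.2.** Let $L\subset\mathfrak g$ be a Lie subring of finite rank over $\mathbb Z$, free as a $\mathbb Z$-module. Assume that $L\otimes\mathbb R=\mathfrak g\oplus\mathfrak c$, where $\mathfrak c$ is compact semisimple or zero, and that the inclusion $L\subset\mathfrak g$ is given by the first projection. A subgroup $\Gamma$ of finite index in
$$
\operatorname{Aut}(L)=\{\gamma\in G\mid\gamma L=L\}
$$
is called an *arithmetic lattice*.

Let $\widetilde{\mathbf G}$ be the simply connected $\mathbb Q$-group with Lie algebra $L_{\mathbb Q}$. We call $\Gamma$ a *congruence lattice* if it contains the image of $\widetilde{\mathbf G}(\mathbb Q)\cap U$ for some compact open subgroup $U\subset\widetilde{\mathbf G}(\mathbb A_f)$.

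This agrees with the usual definition of arithmeticity, because the commensurator of an arithmetic lattice preserves its rational Lie algebra [Bo]. The group $\operatorname{Aut}(L)$ is itself a congruence lattice. So every arithmetic lattice lies in a congruence lattice.

**Definition 1.3.** A subgroup $\Lambda\subset G$ has *type* $(m,R)$ if it is non-elementary, lies in some arithmetic lattice, and has generators $\gamma_1,\dots,\gamma_m$ with $|\gamma_i|_x\le R$ at a common point $x\in X$.

**Proposition 1.4.** *For given $m$ and $R$, the tuples $(\gamma_1,\dots,\gamma_m)$ in Definition 1.3 form finitely many conjugacy classes under $G$.*

*Proof.* Let $\Lambda\subset\operatorname{Aut}(L)$. The Killing form and the Cartan involution at $x$ define a Euclidean norm on $\mathfrak g\oplus\mathfrak c$. An element $\gamma\in\operatorname{Aut}(L)$ acts isometrically on $\mathfrak c$, and
$$
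\|\gamma\|_{\mathfrak g}\le \exp(\kappa|\gamma|_x), \tag{1.2}
$$
where $\kappa$ depends only on $X$.

We first bound the rank of $L$, following [FHR]. The Lie algebra $L_{\mathbb Q}$ is simple, since two commuting non-zero ideals would span commuting non-zero ideals of $\mathfrak g$. Its centroid is a number field $k$, and $e=\dim_kL_{\mathbb Q}\le\dim\mathfrak g$. One archimedean completion of $L_{\mathbb Q}$ is $\mathfrak g$, and the others are compact.

Let $G^\circ$ be the identity component of the Lie group $G$. The group $\Lambda\cap G^\circ$ acts $k$-linearly. It is generated by a finite set $F\subset GL_e(k)$ of words in the $\gamma_i^{\pm1}$ of length at most $2[G:G^\circ]$. Put
$$
h(F)=\frac1{[k:\mathbb Q]}\sum_v[k_v:\mathbb Q_v]\log^+\max_{f\in F}\|f\|_v,
\qquad
\widehat h(F)=\lim_{j\to\infty}\frac{h(F^j)}j .
$$
By [Br, Theorem 1.1], there is $\varepsilon(e)>0$ such that $\widehat h(F)>\varepsilon(e)$ whenever $\langle F\rangle$ is not virtually solvable. This applies to our $F$.

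The entries of the elements of $\langle F\rangle$ have bounded denominators. So the finite places and the compact places give a contribution to $h(F^j)$ which is bounded in $j$. By (1.2),
$$
\varepsilon(e)<\widehat h(F)\le \frac{4\kappa R\,[G:G^\circ]}{[k:\mathbb Q]}.
$$
Hence $\operatorname{rk}L=e[k:\mathbb Q]$ is bounded in terms of $X$ and $R$.

Now fix a word $w$. The characteristic polynomial of $w(\gamma_1,\dots,\gamma_m)$ on $L$ has integral coefficients and bounded degree. Its roots are bounded by (1.2). There are finitely many such polynomials, so the trace of this element on $\mathfrak g$ takes finitely many values.

By Lemma 1.1 the representation of $\Lambda$ on $\mathfrak g$ is semisimple. A semisimple representation of given dimension of a finitely generated free group is determined by the traces of a fixed finite set of words [P]. Our tuples therefore lie in finitely many $GL(\mathfrak g)$-conjugacy classes.

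Finally, one $GL(\mathfrak g)$-class of tuples meets $G^m$ in finitely many $G$-classes. Over $\mathbb C$ this is Richardson's theorem for reductive subgroups of the general linear group ([Ri]; see [Sl] for tuples). It passes to $\mathbb R$ because the real points of a complex orbit form finitely many real orbits [BH, §2]. $\square$

### 1.3. The congruence closure

A group $\Lambda$ of type $(m,R)$ may have infinite covolume on $S(\Lambda)$. The next lemma replaces it by a group of finite covolume. It is essential that the replacement does not depend on the ambient lattice.

**Lemma 1.5.** *To every non-elementary subgroup $\Lambda$ of an arithmetic lattice one can attach a subgroup $\Lambda^\sharp\subset G$, depending only on $\Lambda$ and compatibly with conjugation, such that:*

(1) *$\Lambda^\sharp$ preserves $S(\Lambda)$, and $\Lambda^\sharp\backslash S(\Lambda)$ has finite volume;*

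(2) *every congruence lattice containing $\Lambda$ contains $\Lambda^\sharp$.*

*Proof.* Let $B$ be the $\mathbb Q$-span of $\Lambda$ in $\operatorname{End}_{\mathbb R}(\mathfrak g)$. Whenever $\Lambda\subset\operatorname{Aut}(L)$, restriction embeds $B$ in $\operatorname{End}_{\mathbb Q}(L_{\mathbb Q})$. In particular $B$ is finite-dimensional.

Let $\mathbf H$ be the Zariski closure of $\Lambda$ in the algebraic $\mathbb Q$-group of units of $B$. It depends only on $\Lambda$. For each $L$ as above it is also the Zariski closure of $\Lambda$ in $\operatorname{Aut}(L_{\mathbb Q})$. Thus the natural map $\mathbf H(\mathbb R)\to G$ has compact kernel, and its image has finite index in the group $H$ of Lemma 1.1. It follows that $\mathbf H$ is reductive.

Let $\pi:\widetilde{\mathbf H}\to[\mathbf H^\circ,\mathbf H^\circ]$ be the simply connected cover, and put
$$
\widetilde\Lambda=\{g\in\widetilde{\mathbf H}(\mathbb Q)\mid\pi(g)\in\Lambda\}.
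$$
The commutator map of $\mathbf H^\circ$ lifts to a $\mathbb Q$-morphism $\mathbf H^\circ\times\mathbf H^\circ\to\widetilde{\mathbf H}$. So $\pi(\widetilde\Lambda)$ contains the commutator subgroup of $\Lambda\cap\mathbf H^\circ$, and $\widetilde\Lambda$ is Zariski dense in $\widetilde{\mathbf H}$.

The closure $V$ of $\widetilde\Lambda$ in $\widetilde{\mathbf H}(\mathbb A_f)$ is compact, because $\Lambda$ preserves $L$ and $\pi$ is proper on adelic points. The strong approximation theorem [No], [We] says that a Zariski dense subgroup of the integral points of a connected simply connected semisimple $\mathbb Q$-group has open closure in its finite adelic points. Hence $V$ is open, and $\Delta=\widetilde{\mathbf H}(\mathbb Q)\cap V$ is an arithmetic group. We define
$$
\Lambda^\sharp=\pi(\Delta)\subset \mathbf H(\mathbb Q)\subset G .
$$

By [BH], $\Delta$ is a lattice in $\widetilde{\mathbf H}(\mathbb R)$. The latter group acts properly on $S(\Lambda)$, and transitively by Lemma 1.1. This proves (1).

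Let $\Gamma\supset\Lambda$ be a congruence lattice, with $\widetilde{\mathbf G}$ and $U$ as in Definition 1.2. The map $\pi$ lifts to a $\mathbb Q$-homomorphism $\varphi:\widetilde{\mathbf H}\to\widetilde{\mathbf G}$. For $g\in\Delta$ choose $\lambda\in\widetilde\Lambda$ with $\lambda^{-1}g\in\varphi^{-1}(U)$. Both $\pi(\lambda)$ and $\pi(\lambda^{-1}g)$ belong to $\Gamma$. This proves (2). $\square$

**Corollary 1.6.** *There is a constant $\rho(m,R)$ with the following property. Let $\Gamma$ be a congruence lattice, let $\Lambda\subset\Gamma$ have type $(m,R)$, and let $x\in S(\Lambda)$. Then at least one of the following holds:*

(1) *$|\gamma|_x\le1$ for some $\gamma\in\Gamma\setminus\{1\}$;*

(2) *there is a set $F\subset\Gamma$ of at most $m$ elements, each moving $x$ by at most $\rho(m,R)$, such that $\langle F\rangle$ is non-elementary and $S(\langle F\rangle)=S(\Lambda)$.*

*Proof.* By Proposition 1.4 it is enough to find a constant for one group $\Lambda$ with a fixed generating set $F_0$, uniformly in $\Gamma$.

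Consider the points of $S(\Lambda)$ which are moved by more than $1$ by every non-trivial element of $\Lambda^\sharp$. The balls of radius $1/2$ around them embed in $\Lambda^\sharp\backslash S(\Lambda)$. Since the volume is finite, these points lie in $\Lambda^\sharp K$ for a compact set $K$ depending only on $\Lambda$.

If (1) fails, then $x$ is such a point, because $\Lambda^\sharp\subset\Gamma$. Write $x=gy$ with $g\in\Lambda^\sharp$ and $y\in K$. The set $F=gF_0g^{-1}$ satisfies (2) with the constant $\max\{|\gamma|_z:\gamma\in F_0,\ z\in K\}$. $\square$

### 1.4. Points of large injectivity radius

The next proof follows the idea of Kazhdan and Margulis [KM] of moving a point so as to lengthen all the shortest elements.

**Proposition 1.7.** *Fix $R>0$. Every congruence lattice $\Gamma$ outside a finite set of conjugacy classes has a point $x\in X$ such that $|\gamma|_x>R$ for all $\gamma\in\Gamma\setminus\{1\}$.*

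*Proof.* The function $\iota(x)=\min_{\gamma\ne1}|\gamma|_x$ is continuous, $\Gamma$-invariant and not identically zero. Since the covolume is finite, the sets $\{\iota\ge c\}$ with $c>0$ are compact modulo $\Gamma$. So $\iota$ attains a maximum $s>0$ at some point $x$.

Suppose that $s\le R$. Put $F=\{\gamma\in\Gamma:|\gamma|_x=s\}$ and $\Lambda=\langle F\rangle$. The points $\gamma x$, $\gamma\in F$, are $s$-separated and lie in a ball of radius $s$. Comparing volumes gives $\#F\le m$, where $m$ depends only on $X$ and $R$.

We claim that $\Lambda$ is non-elementary and $S(\Lambda)=X$. Otherwise $\Lambda$ preserves a proper subspace, or all the horoballs with some centre. Let $C$ be the closed neighbourhood of that subspace (of radius possibly zero), or the horoball, which has $x$ on its boundary. Move $x$ a small distance along an outward normal to $C$. By the strict form of (1.1), the displacement of every element of $F$ increases. By discreteness, that of every other non-trivial element stays above $s$. This contradicts the maximality of $s$.

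Thus $\Lambda$ has type $(m,R)$, and $\Lambda^\sharp$ is a lattice in $G$ contained in $\Gamma$. By Proposition 1.4 there are finitely many possible $\Lambda^\sharp$ up to conjugacy. A lattice in $G$ lies in only finitely many lattices [Wa], and the proposition follows. $\square$

## §2. Locally quasiconvex sets and rotating families

### 2.1. From local to global quasiconvexity

A set $Y\subset X$ is *$Q$-quasiconvex* if every segment with ends in $Y$ lies in the $Q$-neighbourhood of $Y$.

**Definition 2.1.** A set $W\subset X$ is *$D$-locally quasiconvex* if, for all $x,y\in W$ with $d(x,y)\le D$, every point of $[x,y]$ is within distance $2$ of a point of $W$. The *$D$-components* of $W$ are the classes of the equivalence relation on $W$ generated by $d(x,y)\le D$.

**Lemma 2.2.** *There are constants $D_0\ge5$ and $Q$ such that, for any $D\ge D_0$, all $D$-components of a $D$-locally quasiconvex set are $Q$-quasiconvex.*

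*Proof.* Call a finite sequence in $W$ a chain if consecutive points are at distance at most $5$. Let $x,y\in W$ with $d(x,y)\le D$. Divide $[x,y]$ into pieces of length at most $1$ and move the interior division points into $W$. This gives a chain from $x$ to $y$ with at most $d(x,y)+1$ steps.

So any two points of a $D$-component are joined by a chain in that component. Take one, $x_0,\dots,x_s$, with the least number of steps. If $|i-j|\le D/5$, then $d(x_i,x_j)\le D$, and minimality gives
$$
|i-j|-1\le d(x_i,x_j)\le5|i-j| .
$$
We now use the local-to-global theorem for quasigeodesics and their stability [CDP, Chapter 3]. They give constants $J\ge1$ and $Q$ such that any sequence satisfying these inequalities for $|i-j|\le J$ is at Hausdorff distance at most $Q$ from $[x_0,x_s]$. Take $D_0=5J$. $\square$

### 2.2. Collapsing the components

Let $W$ be $D$-locally quasiconvex, with $D\ge D_0$. Partition $X$ into the $D$-components of $W$ and the single points of $X\setminus W$. Let $\widehat X$ be the graph whose vertices are the parts of this partition. Two distinct parts are joined by an edge of length one if they contain points at distance at most $1$. The graph is connected, and the natural map $q:X\to\widehat X$ satisfies
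$$
\widehat d(qx,qy)\le d(x,y)+1. \tag{2.1}
$$

**Lemma 2.3.** *The graph $\widehat X$ is $\delta$-hyperbolic for a constant $\delta\ge1$ independent of $W$ and $D$.*

*Proof.* We use the criterion of Masur–Schleimer and Bowditch [Bw2, Proposition 3.1]. Suppose that any two vertices $v,w$ of a connected graph lie in a chosen connected subgraph $P(v,w)$, and that for some $h$:

- $P(v,w)$ lies in the $h$-neighbourhood of $P(v,u)\cup P(u,w)$ for every vertex $u$;
- $P(v,w)$ has diameter at most $h$ when $v$ and $w$ are equal or adjacent.

Then the graph is hyperbolic with a constant depending only on $h$.

Choose a point $p_v$ in each part $v$, and let $P(v,w)$ be the subgraph spanned by $q([p_v,p_w])$. The first condition follows from (2.1) and the thinness of triangles in $X$.

For the second, take $a\in v$ and $b\in w$ with $d(a,b)\le1$. The segment $[p_v,p_w]$ lies in the $2$-neighbourhood of $[p_v,a]\cup[a,b]\cup[b,p_w]$. By Lemma 2.2 it lies in the $(Q+3)$-neighbourhood of $v\cup w$. So $h=2Q+9$ suffices. $\square$

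### 2.3. A criterion for infinite index

Let a group act isometrically on a $\delta$-hyperbolic geodesic space. Take an invariant set of points, called *apices*, and let $G_c$ be the stabilizer of the apex $c$. This family is *very rotating* if the following holds for each apex $c$ and each $\gamma\in G_c\setminus\{1\}$: whenever
$$
20\delta\le d(u,c),\,d(v,c)\le40\delta,\qquad d(\gamma u,v)\le15\delta, \tag{2.2}
$$
every geodesic from $u$ to $v$ contains $c$.

By [DGO, Theorem 5.3], if the family is very rotating and distinct apices are at distance at least $200\delta$, then the group generated by all the $G_c$ is the free product of some of them.

From now on we fix
$$
D=\max(D_0,200\delta),\qquad r_0=100\delta, \tag{2.3}
$$
with $D_0$ and $\delta$ from Lemmas 2.2 and 2.3.

**Theorem 2.4.** *Let $\Gamma\subset G$ be an arithmetic lattice, and let $W\subset X$ be a $\Gamma$-invariant set. Assume that:*

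(1) *$W$ contains every point $x$ such that $|\gamma|_x\le r_0$ for some $\gamma\in\Gamma\setminus\{1\}$;*

(2) *$W$ is $D$-locally quasiconvex;*

(3) *some point of $X$ is at distance greater than $Q$ from $W$.*

*Then the stabilizers in $\Gamma$ of the $D$-components of $W$ generate a subgroup $N$ of infinite index.*

*Proof.* The group $\Gamma$ acts on $\widehat X$. Take the $D$-components as apices. Points in different components are at distance greater than $D$ in $X$. Hence distinct apices are at distance at least $D\ge200\delta$ in $\widehat X$.

We check that the family is very rotating. Assume (2.2), and suppose that some geodesic from $u$ to $v$ avoids $c$. It has length at most $80\delta$ and stays within $80\delta$ of $c$, so it contains no apex. A geodesic from $v$ to $\gamma u$ stays at distance between $5\delta$ and $55\delta$ from $c$, so it contains no apex either.

Let $x$ be a vertex nearest to $u$. We obtain an edge path from $x$ to $\gamma x$, of length at most $95\delta+2\le r_0$, which contains no apex. Its vertices are points of $X\setminus W$, and consecutive ones are at distance at most $1$ in $X$. Thus $x\notin W$ and $|\gamma|_x\le r_0$, contrary to (1).

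Therefore $N$ is a free product of stabilizers of components. Suppose that $N$ has finite index. It is then an arithmetic lattice. By [BS] it is a virtual duality group of dimension at least $\dim X-1\ge2$, and so it has one end. The free product consequently has just one non-trivial factor, which means that $N$ preserves a component $Y$.

The limit set of the lattice $N$ is all of $\partial X$. So every geodesic line is a limit of segments with ends in $Y$. By Lemma 2.2, every point of $X$ is at distance at most $Q$ from $Y$. This contradicts (3). $\square$

## §3. The finiteness theorem

**Theorem 3.1.** *Let $X$ be a rank one symmetric space of non-compact type with $\dim X\ge3$, and let $\ell\ge0$. There are only finitely many conjugacy classes of congruence lattices $\Gamma\subset\operatorname{Isom}(X)$ in which $\Gamma[\ell]$ has finite index.*

We shall construct a set $W$ to which Theorem 2.4 applies.

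### 3.1. The enlarged thin part

Put $r=\max(r_0,\ell+1)$. Define
$$
m_0=m_1=1,\qquad \rho_0=r,\qquad \rho_1=2r+2D,
$$
and, for $2\le j\le\dim X$,
$$
m_j=2m_{j-1},\qquad R_j=\rho_{j-1}+2D,\qquad
\rho_j=\max\bigl(\rho_{j-1},\rho(m_j,R_j)\bigr). \tag{3.1}
$$
Here $\rho(m,R)$ is the constant of Corollary 1.6. All these numbers depend only on $X$ and $\ell$.

For a congruence lattice $\Gamma$, let $W$ be the union of the following closed convex sets.

- *Level $0$:* the sets $T_\gamma=\{x:|\gamma|_x\le r\}$, where $\gamma\in\Gamma\setminus\{1\}$.
- *Level $1$:* the axes of the loxodromic elements of $\Gamma$ with translation length at most $\rho_1$.
- *Level $j\ge2$:* the subspaces $S(\Lambda)$ of dimension exactly $j$, where $\Lambda\subset\Gamma$ has type $(m_j,R_j)$.

The set $W$ is $\Gamma$-invariant.

**Lemma 3.2.** *For every $x\in W$ there are a set $C\ni x$ of some level $j$ and a set $F\subset\Gamma$ with*
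$$
\#F\le m_j,\qquad |\gamma|_x\le\rho_j\quad(\gamma\in F),
$$
*which are related as follows.*

- *If $j=0$, then $F=\{\gamma\}$ with $\gamma\ne1$, and $C=T_\gamma$.*
- *If $j=1$, then $F=\{\gamma\}$ with $\gamma$ loxodromic, and $C$ is its axis.*
- *If $j\ge2$, then $\langle F\rangle$ is non-elementary and $C=S(\langle F\rangle)$.*

*Proof.* For points in sets of level $0$ or $1$ this is the definition. For a point in a set of level $j\ge2$, apply Corollary 1.6. In its first case the point also lies in a set of level $0$, since $r\ge1$. Its second case gives the required $F$. $\square$

**Lemma 3.3.** *The set $W$ is $D$-locally quasiconvex.*

*Proof.* Let $x,x'\in W$ with $d(x,x')\le D$. Choose $(C,F,j)$ for $x$ and $(C',F',j')$ for $x'$ by Lemma 3.2. We may assume $j\ge j'$. Put $\Lambda=\langle F\cup F'\rangle$. Then
$$
\#(F\cup F')\le2m_j,\qquad |\gamma|_x\le\rho_j+2D\quad(\gamma\in F\cup F'). \tag{3.2}
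$$

Suppose first that $\Lambda$ is finite or parabolic. It has no loxodromic element, so $j=j'=0$. Let $\xi\in X\cup\partial X$ be a point fixed by $\Lambda$. The displacement of an element fixing $\xi$ does not increase along a geodesic towards $\xi$. Indeed, it is convex, and it either vanishes at $\xi$ or is bounded on the ray. So the sides $[x,\xi)$ and $[x',\xi)$ lie in $C$ and $C'$. The third side $[x,x']$ lies in their $1$-neighbourhood.

In the remaining cases, let $S$ be the axis of $\Lambda$ if $\Lambda$ is axial, and let $S=S(\Lambda)$ if $\Lambda$ is non-elementary. If $j=0$, then $S$ meets $C$ by (1.1). If $j\ge1$, then $S$ contains $C$; in the non-elementary case this is Lemma 1.1. The same holds for $C'$.

We claim that $S\subset W$. Put $i=\dim S$, so that $i\ge \max(j,1)$. There are three cases.

If $i=j$, then $S=C$.

If $i=1$ and $j=0$, write $F=\{\gamma\}$ and $F'=\{\gamma'\}$. These two elements generate an infinite group of isometries of the line $S$. So one of $\gamma,\gamma',\gamma\gamma'$ acts on $S$ as a non-trivial translation. It moves $x$ by at most $2r+2D=\rho_1$. Hence $S$ is a set of level $1$.

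If $i\ge2$ and $i>j$, then $\Lambda$ has type $(m_i,R_i)$ by (3.1) and (3.2). Hence $S$ is a set of level $i$.

This proves the claim. Choose $a\in C\cap S$ and $a'\in C'\cap S$. The segments $[x,a]$, $[a,a']$ and $[a',x']$ lie in $W$, and $[x,x']$ lies in the $2$-neighbourhood of their union. $\square$

### 3.2. Proof of Theorem 3.1

Condition (1) of Theorem 2.4 holds because $r\ge r_0$. Condition (2) is Lemma 3.3.

By Lemma 3.2, every point of $W$ is moved by at most $\rho_{\dim X}$ by some non-trivial element of $\Gamma$. Apply Proposition 1.7 with $R=\rho_{\dim X}+2Q+2$. For $\Gamma$ outside a finite set of conjugacy classes, it gives a point at distance greater than $Q$ from $W$. This is condition (3). For such $\Gamma$ the group $N$ of Theorem 2.4 has infinite index.

Let $\gamma\ne1$ be one of the generators in (0.1). Since $r>\ell$, the set $T_\gamma$ is non-empty. It is connected and $\gamma$-invariant, so it lies in one $D$-component of $W$, and $\gamma$ stabilizes that component. Thus $\Gamma[\ell]\subset N$. $\square$

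## §4. Some applications

### 4.1. Complex reflection groups

Let $X$ be the complex ball of dimension $n\ge2$. A *complex reflection* is a non-trivial element of finite order in $PU(n,1)$ which fixes a complex hyperplane of $X$ pointwise. An *arithmetic complex reflection group* is an arithmetic lattice generated by complex reflections. It is *maximal* if it lies in no larger group of this kind.

**Theorem 4.1.** *For each $n\ge2$ there are only finitely many conjugacy classes of maximal arithmetic complex reflection groups in $PU(n,1)$. Up to conjugacy, all arithmetic complex reflection groups in $PU(n,1)$ lie in finitely many commensurability classes.*

*Proof.* An arithmetic complex reflection group $\Gamma'$ lies in a congruence lattice $\Gamma=\operatorname{Aut}(L)$. Let $\Gamma^{\mathrm{ref}}$ be the subgroup generated by all complex reflections in $\Gamma$. Then
$$
\Gamma'\subset\Gamma^{\mathrm{ref}}\subset\Gamma[0].
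$$
So $\Gamma[0]$ has finite index, and Theorem 3.1 leaves finitely many possibilities for $\Gamma$ up to conjugacy. This proves the second assertion. If $\Gamma'$ is maximal, then $\Gamma'=\Gamma^{\mathrm{ref}}$. Since $PU(n,1)$ has finite index in $G$, the first assertion follows. $\square$

**Remark.** The same proof works on every $X$ in Theorem 3.1, for lattices generated by arbitrary elements of finite order and parabolic elements. It covers quaternionic reflection groups, and it gives another proof of the real finiteness theorem in each dimension at least three.

### 4.2. Fundamental groups of ball quotients

**Theorem 4.2.** *Fix $n\ge2$. For every congruence lattice $\Gamma\subset PU(n,1)$ outside finitely many conjugacy classes, the smooth projective models of $\Gamma\backslash X$ have infinite fundamental group. The same holds for every arithmetic lattice outside finitely many commensurability classes, taken up to conjugacy.*

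*Proof.* In both cases we may assume that $\Gamma[0]$ has infinite index. In the first case this is Theorem 3.1. In the second, apply that theorem to a congruence lattice containing $\Gamma$.

Let $X^*$ be the union of $X$ and the cusps of $\Gamma$, with the Satake topology. The stabilizer of every point of $X^*$ lies in $\Gamma[0]$. Hence
$$
\Gamma[0]\backslash X^*\longrightarrow\Gamma\backslash X^*
$$
is a connected covering of infinite degree.

The Baily–Borel variety $\Gamma\backslash X^*$ is normal, so a resolution of it has connected fibres. The covering therefore remains connected when pulled back to a resolution. Finally, the fundamental group is a birational invariant of smooth projective varieties. $\square$

**Example 4.3.** *Picard modular groups.* The rational Lie algebra of $PU(n,1;\mathcal O_K)$, $n\ge2$, is an outer form of type $A_n$. The field $K$ is the unique quadratic field over which it becomes inner. So different fields give different commensurability classes. By Theorem 3.1 and Theorem 4.2, statements (a)–(c) of the Introduction hold in each dimension $n\ge2$ for all but finitely many $K$.

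### 4.3. Congruence link complements

Baker and Reid [BR] asked whether only finitely many link complements in $S^3$ are quotients of $\mathbb H^3$ by congruence subgroups of Bianchi groups. The principal congruence examples were classified in [BGR].

**Corollary 4.4.** *Up to isometry, only finitely many hyperbolic link complements in $S^3$ are quotients of $\mathbb H^3$ by congruence lattices.*

*Proof.* The group $\Gamma$ of a hyperbolic link is generated by meridians, which are parabolic. Hence $\Gamma=\Gamma[0]$, and Theorem 3.1 applies. $\square$
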